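\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\SI}{\mathcal{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Dol}{\mathrm{Dol}}

\title[Period maps, Euler characteristic, and simplicial volume]{Period maps, Euler characteristic, and simplicial volume of K\"ahler manifolds}
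\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov asked whether a closed aspherical manifold with nonzero Euler characteristic has positive simplicial volume. For compact K\"ahler manifolds with linear fundamental group, we show that the hypothesis and the conclusion each force the same geometric structure: a complex variation of Hodge structure with generically immersive period map. More generally, we prove that such a variation exists on every compact K\"ahler manifold having a big representation with semisimple Zariski closure. No rigidity, discreteness or integrality is assumed. The main step is a strong form of Simpson's ubiquity theorem, obtained from the volume growth of hyperk\"ahler moduli spaces. As an application, we answer Gromov's question for aspherical K\"ahler manifolds whose fundamental group embeds in a product of copies of $\GL_3(\CC)$.
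\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The simplicial volume $\|M\|$ of a closed oriented manifold is the $\ell^1$-seminorm of its real fundamental class \cite{Gr82}. It is positive exactly when some bounded cocycle pairs nontrivially with that class, and such cocycles are hard to produce from topological information alone. The following problem is the standard test.

\begin{question}[{\cite[p.~232]{Gr93}}]\label{q:gromov}
Let $M$ be a closed oriented aspherical manifold with $\chi(M)\neq0$. Is $\|M\|$ positive?
\end{question}

Positive answers usually start from a geometric structure. Kim and Wan \cite{KW} treat nonpositively curved $4$-manifolds. Bucher, Francaviglia and Rago \cite{BFR} treat convex projective manifolds of every dimension, using the projective structure to straighten simplices. Tamburelli \cite{Ta} then showed that the irreducible ones have positive simplicial volume.

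Here we ask whether the geometric structure can be derived instead of assumed. We consider compact K\"ahler manifolds whose fundamental group is \emph{linear}, that is, embeds in some $\GL_N(\CC)$. The natural structure in this setting is a period map. By a \emph{variation} we always mean a polarised complex variation of Hodge structure. A representation of $\pi_1(X)$ is \emph{big} if it has infinite image on the fundamental group of a resolution of every positive-dimensional irreducible subvariety through a very general point. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a compact K\"ahler manifold and let $\rho:\pi_1(X)\to\GL_N(\CC)$ be a big representation whose image has semisimple Zariski closure. Then $X$ carries a variation whose period map is generically immersive.
\end{theorem}

Semisimplicity refers to the identity component. It cannot be dropped, as complex tori show.

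When $\rho$ is rigid and integral, Theorem \ref{thm:main} follows from the work of Simpson \cite{Si92}, and in rank two it follows from the classification of Corlette and Simpson \cite{CS}. In general, Simpson's ubiquity theorem deforms $\rho$ to a variation, but this variation may be unitary, with constant period map. For this reason, the study of linear representations of K\"ahler groups has combined period maps with harmonic maps to Euclidean buildings. That is how one proves that the manifolds in Theorem \ref{thm:main} are of general type \cite{Zuo,CCE} and have degenerate entire curves \cite{CDY}. The same combination underlies the reductive Shafarevich theorem \cite{Ey} and the Hopf--Thurston inequality for aspherical projective manifolds with linear fundamental group \cite{DW}. Theorem \ref{thm:main} says that in the semisimple case period maps alone already have full rank.

Both sides of Question \ref{q:gromov} lead to this structure.

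\begin{theorem}\label{thm:invariants}
Let $X$ be a compact K\"ahler manifold with linear fundamental group. Suppose that $\|X\|>0$, or that $X$ is aspherical and $\chi(X)\neq0$. Then $X$ carries a variation whose period map is generically immersive.
\end{theorem}

The proof controls the ranks of the summands of the variation. In low rank these summands define bounded classes, and we obtain a new case of Question \ref{q:gromov}.

\begin{theorem}\label{thm:gromov}
Let $X$ be an aspherical compact K\"ahler manifold whose fundamental group embeds in $\GL_3(\CC)^m$ for some $m$. If $\chi(X)\neq0$, then $\|X\|>0$.
\end{theorem}

We do not settle Question \ref{q:gromov} for all K\"ahler manifolds with linear fundamental group. Theorem \ref{thm:invariants} reduces that case to the following problem.

\begin{question}
Does an aspherical projective manifold with a generically immersive period map have positive simplicial volume?
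\end{question}

\medskip

Call a local system \emph{strongly irreducible} if it is irreducible on every connected finite cover. The core of the paper is the following strengthening of the ubiquity theorem.

\begin{theorem}\label{thm:ubiquity}
Let $X$ be a smooth projective variety. Let $Y$ be an irreducible component of the $\operatorname{SL}_N(\CC)$-character variety of $\pi_1(X)$ which contains a strongly irreducible local system. Then there are finitely many variations in $Y$ such that, over a dense Zariski open subset of $X$, every tangent vector killed by their Higgs fields is killed by the Higgs field of every point of $Y$.
\end{theorem}

In particular, if $\dim Y>0$ then $Y$ contains a non-unitary variation. This special case shows the idea. The variety $Y$ is hyperk\"ahler away from its singularities, say of real dimension $4k$. Let $V(s)$ be the volume of the set of Higgs bundles of energy at most $s$. Multiplying the Higgs field by $t\geq1$ multiplies volume by $t^{2k}$ and energy by at most $t^2$. So $V(s)/s^k$ is nondecreasing. It is bounded, because on the character variety the energy is a K\"ahler potential which grows like the square of a logarithm. If all variations in $Y$ are unitary, then the energy has no positive critical value, and $V$ is a polynomial by the Duistermaat--Heckman theorem \cite{DH}. Hence $V(s)/s^k$ is constant. This forces the Higgs fields to be normal matrices, which contradicts strong irreducibility.

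In general we run this argument along the kernel of a period map. Its leaves need not be closed, so the polarisation degenerates and we need uniform estimates. This occupies Sections \ref{sec:defect}--\ref{sec:kernel}. To pass from Theorem \ref{thm:ubiquity} to Theorem \ref{thm:main} we need a relative integrality statement. We prove it in Section \ref{sec:integrality} by the counting method of Esnault and Groechenig \cite{EG}, in the form developed by de Jong and Esnault \cite{dJE}.

Localisation for the energy goes back to Hitchin \cite{Hi}, and equivariant volumes of Higgs moduli spaces to \cite{MNS}. Hyperk\"ahler structures for higher-dimensional bases are due to Fujiki \cite{Fu}.

\section{Local systems, Higgs bundles, and energy forms}\label{sec:prelim}

Until the end of Section \ref{sec:integrality}, $X$ is a connected smooth projective variety of dimension $n$, and $N\geq2$. We use the following results of Corlette and Simpson \cite{Co,Si92,Si94}.
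\begin{enumerate}
\item Semisimple local systems correspond to polystable Higgs bundles $(E,\theta)$ with vanishing Chern classes, and irreducible ones to stable ones. The bundle $E$ has a harmonic metric, and the flat connection is $\nabla_E+\theta+\theta^*$, where $\nabla_E$ is the Chern connection. All this commutes with pull-back.
\item In rank $N$ and with trivial determinant, the affine character variety $M_B(X)$ is homeomorphic to the moduli space $M_\Dol(X)$ of Higgs bundles. We write $M(X)$ for the common topological space. Pull-back is algebraic for both structures.
\item The action $t\cdot(E,\theta)=(E,t\theta)$ of $\CC^*$ on $M_\Dol(X)$ is algebraic. Its fixed points are the variations, and for these $\theta$ is the differential of the period map.
\item The Hitchin map, given by the characteristic polynomial of $\theta$, is proper. Its zero fibre, the \emph{nilpotent cone}, is therefore compact. Every orbit converges to a fixed point as $t\to0$. As $t\to\infty$, orbits in the nilpotent cone converge to fixed points, and all others leave every compact set.
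\end{enumerate}
The irreducible components of a complex variety are the closures of the connected components of its set of topological manifold points. Hence $M_B(X)$ and $M_\Dol(X)$ have the same irreducible components.

\begin{definition}
The \emph{energy form} of $y=(E,\theta)$ is $\beta_y\coloneqq i\tr(\theta\wedge\theta^*)$.
\end{definition}

This $(1,1)$-form is closed, because $\nabla_E\theta=0$. It is semipositive, and its kernel is that of $\theta:TX\to\operatorname{End}E$. For a variation $E=\bigoplus E^p$ with components $\theta_p:E^p\to E^{p-1}\otimes\Omega^1_X$, put $\beta_p=i\tr(\theta_p\wedge\theta_p^*)$. The curvature of $\nabla_E$ is $-[\theta,\theta^*]$, so
\begin{equation}\label{eq:hodge}
2\pi c_1(E^p)=[\beta_p]-[\beta_{p+1}],\qquad [\beta_y]=2\pi\sum_p p\,c_1(E^p).
\end{equation}
In particular, for a variation, $[\beta_y]/2\pi$ is the class of a nef line bundle.

\begin{lemma}\label{lem:open}
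The set $\SI\subset M_B(X)$ of strongly irreducible local systems is Zariski open and defined over $\Q$.
\end{lemma}
\begin{proof}
Let $V$ be an irreducible representation of $\Gamma=\pi_1(X)$ which is reducible on a normal subgroup $\Gamma_0$ of finite index. If it has several $\Gamma_0$-isotypic components, the stabiliser of one of them has index at most $N$. Otherwise $V=V_1\otimes V_2$ with $\dim V_2\geq2$, and $\Gamma$ acts on $\mathbb P(V_2)$ through a finite group. By Jordan's theorem, a subgroup of index bounded in terms of $N$ fixes a point of $\mathbb P(V_2)$. In both cases $V$ is reducible on a subgroup of bounded index. There are only finitely many such subgroups, and irreducibility on each is an open condition defined over $\Q$.
\end{proof}

\section{The definition of the defect}\label{sec:defect}

\subsection{Metrics from curves.}
Let $C$ be a curve of genus at least two. The stable locus of $M(C)$ is a hyperk\"ahler manifold \cite{Hi,Fu}. We denote by $g$ its metric, by $I$ and $J$ the Dolbeault and Betti complex structures, and by $\omega_I,\omega_J$ their K\"ahler forms. Let $f(y)=\int_C\beta_y$, and let $\xi$ be the vector field of the flow $y\mapsto e^\tau\cdot y$. With a suitable normalisation of $g$, and with $d^c_Jf=-df\circ J$, one has
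\begin{equation}\label{eq:basic}
df=g(\xi,\cdot),\qquad \omega_J=dd^c_Jf,\qquad g(\xi,\xi)\leq2f.
\end{equation}
The inequality holds because $\xi$ is the harmonic projection of the vector $(0,\theta)$, whose squared $L^2$-norm is $2f$. The function $f$ is continuous on all of $M(C)$ and invariant under the unit circle. By Fan \cite[Theorem E]{Fan}, $\omega_I$ has continuous local potentials near every point of $M_\Dol(C)$, stable or not.

Fix an irreducible component $Y$ of $M(X)$ of positive dimension which contains a stable point. It is $\CC^*$-invariant. We write $Y_B$ and $Y_\Dol$ for its two reduced algebraic structures.

By a \emph{test curve} we mean a smooth complete intersection curve of very ample divisors. Fix one, $C_0$. By the Lefschetz theorem $\pi_1(C_0)$ surjects onto $\pi_1(X)$. So restriction $r:Y\to M(C_0)$ is a closed embedding for the Betti structures, and it preserves stability.

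Let $Y^\circ$ be the set of stable points at which $r(Y)$ is a $C^\infty$ submanifold. An analytic set which is a $C^\infty$ submanifold is a complex submanifold. Moreover, a holomorphic homeomorphism from a reduced space onto a manifold is biholomorphic. Hence $Y^\circ$ is smooth, dense and Zariski open in both $Y_B$ and $Y_\Dol$. It is a connected hyperk\"ahler submanifold of the stable locus of $M(C_0)$. We write $4k$ for its real dimension.

\subsection{The defect.}
Let $\K\subset H_2(X;\R)$ be the convex cone generated by the classes of test curves. Let $\overline\K$ be its closure, and $\K^\circ$ its interior in its linear span.

\begin{definition}
For $c$ in the span of $\K$ we set
$$f_c(y)\coloneqq\langle[\beta_y],c\rangle,\qquad g_c\coloneqq dd^c_Jf_c(\cdot,J\cdot),\qquad u_c\coloneqq2f_c-g_c(\xi,\xi).$$
The function $f_c$ is continuous on $Y$, while $g_c$ and $u_c$ are defined on $Y^\circ$. We call $u_c$ the \emph{defect}.
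\end{definition}

These three objects are linear in $c$, and for a test curve $C$ they are pulled back from $M(C)$. Thus $df_c=g_c(\xi,\cdot)$ for all $c$, and $f_c,g_c,u_c\geq0$ for $c\in\overline\K$.

A class $c\in\K^\circ$ is a positive combination of test curves in which $C_0$ occurs. So $g_c$ is a hyperk\"ahler metric for $I$ and $J$, and its form $\omega_I$ has continuous local potentials on $Y_\Dol$. There is at most one torsion-free connection preserving $I$ and $J$ \cite{Ob}. All these metrics therefore have the same Levi-Civita connection $\nabla$, and by linearity every $g_c$ is parallel.

Fix $A\in\K^\circ$ and let $\mu$ be the volume measure of $g_A$. The volume measure of any $g_c$ with $c\in\K^\circ$ is a constant multiple of $\mu$.

\begin{lemma}\label{lem:div}
If $S$ is a parallel endomorphism of $TY^\circ$ commuting with $J$, then $\dv(S\xi)=\frac12\tr S$. In particular $\dv\xi=2k$.
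\end{lemma}
\begin{proof}
The endomorphism $H=\nabla\xi$ is the Hessian of $f_A$ for $g_A$. The second identity in \eqref{eq:basic} reads $H+J^{-1}HJ=\mathrm{Id}$. Hence $\dv(S\xi)=\tr(SH)=\frac12\tr S$.
\end{proof}

\section{The volume relation}\label{sec:volume}

In this section we fix $c\in\K^\circ$ and write $f=f_c$. We study
$$V_c(s)\coloneqq\mu\{f\leq s\}.$$
Let $m_c$ be the maximum of $f$ on the compact set of variations in $Y$.

\begin{lemma}\label{lem:growth}
The function $f$ is proper on $Y$. The ratio $V_c(s)/s^k$ is nondecreasing and has a finite limit $a_c$ as $s\to\infty$.
\end{lemma}
\begin{proof}
For $\tau\geq0$, the flow $e^\tau$ multiplies $\mu$ by $e^{2k\tau}$ by Lemma \ref{lem:div}. It multiplies $f$ by at most $e^{2\tau}$, since $\xi f\leq2f$. This gives monotonicity.

Embed $Y_B$ in an affine space by finitely many traces $z_j$, and put $\psi=\log(1+\sum|z_j|^2)$. We claim that, for some constant $C_1$,
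\begin{equation}\label{eq:log}
f\leq C_1(1+\psi)^2,\qquad \psi\leq C_1(1+\sqrt f).
\end{equation}
It suffices to prove this when $c$ is the class of a test curve $C$. Then $f$ is a multiple of the energy of the equivariant harmonic map from the universal cover of $C$ to the symmetric space of $\operatorname{SL}_N(\CC)$. By the Eells--Sampson estimate this map has Lipschitz constant $O(\sqrt f)$. This bounds translation lengths and gives the second inequality.

For the first, conjugate the representation so that the tuple of matrices of a symmetric generating set has minimal norm in its orbit. Minimal tuples form a closed cone, on which the invariants of positive degree vanish simultaneously only at the origin. By homogeneity, the norm is bounded by a polynomial in the $|z_j|$. So the generators move a point of the symmetric space by $O(1+\psi)$. Geodesic coning over a triangulation of $C$ gives an equivariant map with Lipschitz constant $O(1+\psi)$. Since the harmonic map minimises energy, \eqref{eq:log} follows. In particular $f$ is proper.

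On a resolution of $Y_B$, the functions $f$ and $\psi$ are continuous and plurisubharmonic. For $R\geq1$ put $v=C_2R(\psi-R)-1$. By \eqref{eq:log} we can choose $C_2$, independently of $R$, so that $v>f$ on $\{\psi=2R\}$. The set $D=\{v<f\}\cap\{\psi<2R\}$ contains $\{\psi\leq R\}$ and is relatively compact in $\{\psi<2R\}$. The comparison principle \cite{BT} gives
$$\int_{\{\psi\leq R\}}(dd^c_Jf)^{2k}\leq\int_D(dd^c_Jv)^{2k}\leq(C_2R)^{2k}\int_{Y^\circ}(dd^c_J\psi)^{2k}.$$
The last integral is a multiple of the degree of $Y_B$, so it is finite. The measure $(dd^c_Jf)^{2k}$ is a multiple of $\mu$. Taking $R=C_1(1+\sqrt s)$ yields $V_c(s)=O(s^k)$.
\end{proof}

The next lemma is the Duistermaat--Heckman theorem for $Y$. We prove it because $Y$ is singular.

\begin{lemma}\label{lem:poly}
On $(m_c,\infty)$, the function $V_c$ is a polynomial.
\end{lemma}
\begin{proof}
We use the complex structure $I$ and write $\omega$ for the corresponding form of $g_c$. Let $Y^+\subset Y$ be the complement of the nilpotent cone. The function $\tau\mapsto f(e^\tau y)$ is strictly increasing unless $y$ is fixed, as one sees by applying \eqref{eq:basic} to the stable summands of $y$. It follows that $f\leq m_c$ on the nilpotent cone. It also follows that, for $s>m_c$ and $y\in Y^+$, there is a unique $\tau_s(y)$ with $f(e^{\tau_s(y)}y)=s$. It depends continuously on $(s,y)$. Set
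$$\pi_s(y)=e^{\tau_s(y)}y,\qquad \f_s(y)=\int_0^{\tau_s(y)}\big(f(e^\tau y)-s\big)\,d\tau.$$
We have $\iota_\xi\omega=d^cf$ and $d^cf(\xi)=0$. Cartan's homotopy formula gives, on $Y^\circ\cap Y^+$,
\begin{equation}\label{eq:reduced}
\pi_s^*\omega-\omega=d\int_0^{\tau_s}(e^\tau)^*d^cf\,d\tau=dd^c\f_s.
\end{equation}

The action of $\CC^*$ on $Y^+$ is proper, and $P=Y^+/\CC^*$ is a compact complex space of dimension $2k-1$. The form $\pi_s^*\omega$ is the pull-back of the reduced K\"ahler form $\omega_s$, which is defined on a dense Zariski open subset of $P$.

Using the Hitchin map, choose regular functions $h_j$ on $Y_\Dol$, homogeneous of one weight $w>0$, whose common zero set is the nilpotent cone. The quotients of the slices $\{h_j=1\}$ by the $w$-th roots of unity cover $P$. Restrict \eqref{eq:reduced} to these slices and average over the roots of unity. This shows that $\omega_s$ has continuous local potentials on $P$.

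Let $\nu=\frac1{2w}\log\sum|h_j|^2$. Then $dd^c\nu$ descends to a smooth closed form $\eta$ on $P$. Since $\partial_s\f_s=-\tau_s$ and $\tau_s(ty)=\tau_s(y)-\log|t|$, the continuous function $\f_s-\f_{s_0}-(s-s_0)\nu$ is $\CC^*$-invariant. Therefore
$$\omega_s=\omega_{s_0}+(s-s_0)\eta+dd^c(\text{a continuous function on }P).$$
On a resolution of $P$, the $\omega_s$ are thus closed positive currents with continuous potentials, whose classes are affine in $s$. Their top powers do not charge proper analytic subsets, and their total masses are cohomological \cite{BT}, \cite[Chapter III]{De}. So $\int_P\omega_s^{2k-1}$ is a polynomial in $s$. By the coarea formula, it is a constant multiple of $V_c'(s)$.
\end{proof}

\begin{corollary}\label{cor:markov}
For every $s>0$,
$$0\leq a_cs^k-V_c(s)\leq k^2m_c\,a_c\,s^{k-1}.$$
\end{corollary}
\begin{proof}
By Lemmas \ref{lem:growth} and \ref{lem:poly}, on $(0,1/m_c)$ the function $p(x)=x^kV_c(1/x)$ is a polynomial of degree at most $k$, with $0\leq p\leq p(0)=a_c$. If $m_c=0$ it is bounded on a half-line, hence constant. Otherwise Markov's inequality for polynomials gives $|p'|\leq k^2m_ca_c$ on that interval. This proves the claim for $s>m_c$. For $s\leq m_c$ it follows from $0\leq V_c(s)\leq a_cs^k$.
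\end{proof}

\section{$\e$-perturbations of a degenerate class}\label{sec:eps}

We now let $c$ tend to the boundary of $\overline\K$. We first check that the singularities of $Y$ do not obstruct integration by parts.

\begin{lemma}\label{lem:stokes}
Let $v$ be a smooth vector field on $Y^\circ$ such that $|v|_{g_A}$ and $\dv v$ are $O(e^{-\delta f_A})$ for some $\delta>0$. Then $\int\dv v\,d\mu=0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:growth} and the bound $|df_A|^2\leq2f_A$, we may cut off by functions of $f_A$. So we may assume that $v$ vanishes outside a compact subset $K$ of $Y$. Choose a nonzero regular function $h$ on $Y_B$ which vanishes on $Y\setminus Y^\circ$, with $|h|<1/e$ near $K$. Put $w=\log(-\log|h|)$. Then $-w$ is plurisubharmonic, and $dw\wedge d^c_Jw=dd^c_J(-w)$ where $h\neq0$. The form $\omega_J$ has the continuous potential $f_A$. So the Chern--Levine--Nirenberg inequalities \cite[Chapter III]{De}, applied on a resolution, give $\int_K|dw|^2d\mu<\infty$.

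Let $\kappa$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The field $\kappa(w-j)v$ has compact support in $Y^\circ$, and the gradient of $\kappa(w-j)$ tends to zero in $L^2(K)$ as $j\to\infty$. The lemma follows from the divergence theorem.
\end{proof}

For $c\in\K^\circ$ define the two numbers
$$L(c)\coloneqq\int e^{-f_c}d\mu,\qquad Q(c)\coloneqq\det(g_A^{-1}g_c)^{1/4}.$$
The function $Q$ is homogeneous of degree $k$.

\begin{lemma}\label{lem:uniform}
There is a constant $C$ such that, for all $c\in\K^\circ$,
$$Q(c)\int u_c\,e^{-f_c}d\mu\leq C\,m_c.$$
\end{lemma}
\begin{proof}
Let $c'\in\overline\K$ and $S=g_c^{-1}g_{c'}$. Lemmas \ref{lem:div} and \ref{lem:stokes}, applied to $e^{-f_c}S\xi$, give
\begin{equation}\label{eq:parts}
\int(2f_{c'}-u_{c'})e^{-f_c}d\mu=\tfrac12\tr(g_c^{-1}g_{c'})\,L(c).
\end{equation}
Hence the derivative of $QL$ in the direction $c'$ is $-\frac12Q\int u_{c'}e^{-f_c}d\mu\leq0$. For small $\delta>0$ we have $c-\delta A\in\K$, so
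$$Q(c)L(c)\leq Q(\delta A)L(\delta A)\leq k!\,a_A.$$
The last step uses $V_A(s)\leq a_As^k$. Now replace $c$ by $tc$ and let $t\to0$. Since $t^kL(tc)\to k!\,a_c$, we get
\begin{equation}\label{eq:Qa}
Q(c)\,a_c\leq a_A.
\end{equation}

Taking $c'=c$ in \eqref{eq:parts} gives
$$\int u_ce^{-f_c}d\mu=2\int(f_c-k)e^{-f_c}d\mu=2\int_0^\infty(s-k-1)e^{-s}V_c(s)\,ds.$$
The last integral vanishes if $V_c(s)$ is replaced by $a_cs^k$. By Corollary \ref{cor:markov}, it is therefore at most $m_ca_c$ times a constant depending only on $k$. We conclude by \eqref{eq:Qa}.
\end{proof}

\begin{theorem}\label{thm:defect}
Let $T\in\overline\K$, and suppose that $f_T$ vanishes at every variation in $Y$. Then $f_T(t\cdot y)=t^2f_T(y)$ for all $y\in Y$ and $t>0$.
\end{theorem}
\begin{proof}
Since $\xi f_T=2f_T-u_T$, it suffices to prove that $u_T=0$. For $0<\e\leq1$ put
$$c_\e=T+\e A\in\K^\circ,\qquad W(\e)=\int u_T\,e^{-f_{c_\e}}d\mu.$$
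The kernel of $g_T$ is a parallel quaternionic subbundle, say of real rank $4l$. So $Q(c_\e)$ is at least a positive constant times $\e^l$. We also have $u_T\leq u_{c_\e}$, and $m_{c_\e}=\e m_A$ by hypothesis. Lemma \ref{lem:uniform} gives
\begin{equation}\label{eq:upper}
\e^lW(\e)=O(\e).
\end{equation}

We claim that $f_T$ and $u_T$ are constant along $\ker g_T$. If $v\in\ker g_T$, then $df_T(v)=g_T(\xi,v)=0$. The Hessian $g_T(\nabla_\cdot\,\xi,\cdot)$ of $f_T$ is symmetric, so
$$v\big(g_T(\xi,\xi)\big)=2g_T(\nabla_v\xi,\xi)=2g_T(\nabla_\xi\xi,v)=0.$$
This proves the claim.

Let $\xi_0$ be the $g_A$-orthogonal projection of $\xi$ to $\ker g_T$. By the claim and Lemma \ref{lem:div},
$$\dv\big(u_Te^{-f_{c_\e}}\xi_0\big)=u_Te^{-f_{c_\e}}\big(2l-\e\,g_A(\xi_0,\xi_0)\big).$$
We integrate by Lemma \ref{lem:stokes} and use $g_A(\xi_0,\xi_0)\leq2f_A$. The result is $lW(\e)\leq-\e W'(\e)$. So $\e^lW(\e)$ is nonincreasing, and $W(1)\leq\e^lW(\e)$. Letting $\e\to0$ in \eqref{eq:upper} gives $W(1)=0$. As $u_T\geq0$, it vanishes identically.
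\end{proof}

\section{Computing the kernel of the Higgs fields}\label{sec:kernel}

We first fix some notation. The components of a Higgs field $\theta$ commute, so they can be simultaneously triangularised over a finite extension of $\CC(X)$. Hence there is a generically finite surjective morphism $X'\to X$, with $X'$ smooth and projective, on which $E$ has a full flag of $\theta$-invariant subbundles $F_1\subset\dots\subset F_N$. We call $X'$ a \emph{spectral cover}. On the successive quotients $\theta$ induces holomorphic $1$-forms $\lambda_1,\dots,\lambda_N$, the \emph{eigenforms}.

\begin{proof}[Proof of Theorem \ref{thm:ubiquity}]
If $Y$ is a point, it is a variation and there is nothing to prove. Otherwise, choose finitely many variations in $Y$ so that the sum $\beta$ of their energy forms has the largest possible generic rank $r$. We may assume $r<n$. On the Zariski open set $U_0$ where the rank is $r$, let $\F=\ker\beta$. Let $\omega_X$ be a K\"ahler form in an ample class, and set
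$$\Theta=\beta^r\wedge\omega_X^{n-1-r}.$$
For a semipositive $(1,1)$-form $\gamma$ we have $\gamma\wedge\Theta\geq0$. At a point of $U_0$, equality holds exactly when $\gamma$ vanishes on $\F$.

Let $T$ be the Poincar\'e dual of $[\Theta]$. By \eqref{eq:hodge}, $[\beta]$ is a limit of positive multiples of ample classes, so $T\in\overline\K$. By the maximality of $r$, the energy form of every variation in $Y$ vanishes on $\F$. Thus Theorem \ref{thm:defect} applies to $T$.

Let $y=(E,\theta)\in Y$ be strongly irreducible, and work on a spectral cover $X'$. Give $(E,t\theta)$ its harmonic metric. Let $n_t$ be the strictly triangular part of $t\theta$ in a unitary frame adapted to the flag. Then
$$\beta_{ty}=t^2\sum_j i\lambda_j\wedge\bar\lambda_j+i\tr(n_t\wedge n_t^*).$$
Let $n_{t,j}$ be the block of $n_t$ which maps $F_j^\perp$ to $F_j$. By the Chern--Weil formula \cite[Lemma 3.2]{Si88}, the class $-2\pi c_1(F_j)$ is represented by the sum of $i\tr(n_{t,j}\wedge n_{t,j}^*)$ and a semipositive form. Every entry of $n_t$ belongs to one of these blocks. Therefore
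$$0\leq\int_{X'}i\tr(n_t\wedge n_t^*)\wedge\Theta\leq-2\pi\sum_j\int_{X'}c_1(F_j)\wedge\Theta.$$
The right side does not depend on $t$. By Theorem \ref{thm:defect}, the middle term is a constant times $t^2$. So it is zero. Taking $t=1$, we find that at a general point the operators $\theta(v)$, for $v\in\F$, are diagonal in a common unitary frame.

On a smaller Zariski open set $U$, their joint eigenspaces locally form holomorphic subbundles. These are mutually orthogonal, and they are $\theta$-invariant because $\theta\wedge\theta=0$. So they are preserved by $\nabla_E$ and by $\theta^*$, hence by the flat connection. The monodromy of $\pi_1(U)$ permutes them, and $\pi_1(U)$ surjects onto $\pi_1(X)$. By strong irreducibility there is only one eigenspace. Since $\tr\theta=0$, we get $\theta|_\F=0$, that is, $f_T(y)=0$.

By Lemma \ref{lem:open}, the strongly irreducible points are dense in $Y$. So $f_T=0$ on $Y$ by continuity. This means that the Higgs field of every point of $Y$ vanishes on $\F$ over $U_0$.
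\end{proof}

\section{Integrality of constant restrictions}\label{sec:integrality}

Spread $X$ out over a finitely generated subring of $\CC$. For a good reduction $X_s$ over a finite field, specialisation maps $\pi_1(X)$ onto a dense subgroup of the geometric fundamental group of $X_s$. So a lisse $\overline\Q_\ell$-sheaf on $X_s$ gives a local system on $X$ whose traces are $\ell$-adic integers. We allow finite extensions of the finite field without mention. We need two results.

\begin{enumerate}
\item[(a)] \emph{Arithmetic lifts} (de Jong and Esnault \cite[Section 2.2]{dJE}, based on Gaitsgory's proof of de Jong's conjecture). Let $\mathcal M$ be the moduli scheme, over the integers of a number field, of absolutely irreducible rank $N$ local systems on $X$ with trivial determinant. Let $z$ be a closed point, above an unramified prime of odd residue characteristic $\ell_0$, at which $\mathcal M_{\mathrm{red}}$ is smooth. Then, for every good reduction $X_s$ of sufficiently large characteristic, $z$ lifts to a $\overline\Z_{\ell_0}$-point of $\mathcal M$ which comes from a lisse sheaf on $X_s$.
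\item[(b)] \emph{Companions} (Drinfeld \cite{Dr}). Consider a smooth variety over a finite field of characteristic different from $\ell_0$ and $\ell$, and an isomorphism $\sigma:\overline\Q_{\ell_0}\to\overline\Q_\ell$. Every irreducible lisse $\overline\Q_{\ell_0}$-sheaf with determinant of finite order has a $\sigma$-companion. This is a lisse $\overline\Q_\ell$-sheaf whose Frobenius characteristic polynomials are obtained by applying $\sigma$. Companions commute with pull-back and determinants, and preserve geometric irreducibility (see \cite[proof of Theorem 1.1]{EG}).
\end{enumerate}

\begin{proposition}\label{prop:integral}
Let $Z\to X$ be a morphism from a connected smooth projective variety. Suppose that pull-back to $Z$ is constant on each irreducible component of $\SI$. Then the traces of these pull-backs are algebraic integers.
\end{proposition}
\begin{proof}
Let $R_1,\dots,R_m$ be the distinct pull-backs, and $\SI=\bigsqcup\SI_j$ the corresponding partition into open sets. By Lemma \ref{lem:open}, $\operatorname{Aut}(\CC)$ permutes the $R_j$. So their traces are algebraic, and the $\SI_j$ are defined over a number field $K\subset\CC$.

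Take $\mathcal M$ over the integers of $K$. By generic smoothness, we can find one prime of $K$, and points $z_1,\dots,z_m$ above it as in (a), such that $z_j$ does not lie in the closure of $\mathcal M_K\setminus\SI_j$. Identify $\overline\Q_{\ell_0}$ with $\CC$ compatibly with this prime.

Now fix any prime $\ell$ and any isomorphism $\sigma:\overline\Q_{\ell_0}\to\overline\Q_\ell$. Choose a good reduction $Z_s\to X_s$ of large characteristic. By (a), there are lisse sheaves $\mathcal L_j$ on $X_s$ which give points of $\SI_j$. After constant twists, their determinants have finite order. Let $\mathcal L_j'$ be their companions. These have geometrically trivial determinant, and they are geometrically irreducible on every finite cover. So, through $\sigma^{-1}$, they give points of $\SI$.

We claim that their pull-backs to $Z$ are pairwise distinct. Write the semisimplification of $\mathcal L_j|_{Z_s}$ as a sum of constant twists of geometrically irreducible sheaves with determinant of finite order. By Chebotarev's theorem, the semisimplification of $\mathcal L_j'|_{Z_s}$ is the corresponding sum of constant twists of their companions. Two geometrically irreducible sheaves are geometrically isomorphic exactly when they differ by a constant twist, and this holds for two sheaves if and only if it holds for their companions. Since the $R_j$ are distinct, the claim follows.

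There are only $m$ possible pull-backs, so each $R_j$ comes from some $\mathcal L_i'$. Hence $\sigma$ maps the traces of $R_j$ to $\ell$-adic integers. As $\ell$ and $\sigma$ are arbitrary, these traces are algebraic integers.
\end{proof}

\section{K\"ahler manifolds with a big representation}\label{sec:big}

Theorem \ref{thm:main} will follow from a more precise statement.

\begin{theorem}\label{thm:precise}
Let $X$ be a smooth projective variety. Let $\rho=\bigoplus\rho_i$ be a big representation, where $\rho_i$ is strongly irreducible of rank $N_i\geq2$ with trivial determinant. Then some direct sum of variations, each of rank one of the $N_i$, has a generically immersive period map.
\end{theorem}
\begin{proof}
Consider the finitely many components $Y$ of the character varieties of ranks $N_i$ which contain a strongly irreducible point. Apply Theorem \ref{thm:ubiquity} to each of them. Let $\beta$ be the energy form of the sum of all the resulting variations, and suppose that its generic rank $r$ is smaller than $n=\dim X$. Define $\F$ and $\Theta$ as in Section \ref{sec:kernel}. Over a Zariski open set, $\F$ is the foliation by the fibres of the period map, and the Higgs field of every point of every $Y$ vanishes on it.

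Choose a countable dense set of points $y$ in the union of the $Y$, and a spectral cover $X'_y$ for each. Let $x\in X$ be very general, so that in particular every $X'_y\to X$ is finite and \'etale over $x$. Let $\Lambda$ be a local leaf of $\F$ through $x$, and let $Z$ be a resolution of its Zariski closure. Then $\dim Z>0$. We show in two steps that $\rho$ has finite image on $\pi_1(Z)$, which contradicts bigness.

$(1)$ \emph{Pull-back to $Z$ is constant on each $Y$.} Fix one of the chosen points $y$. Let $H\subset H^1(X'_y;\CC)$ be the kernel of the cup product with $[\Theta]$. By \eqref{eq:hodge}, $[\Theta]$ is a multiple of a rational class, so $H$ is a rational Hodge substructure. It defines a quotient $B$ of the Albanese variety of $X'_y$.

A holomorphic form $\alpha$ in $H$ satisfies $\int i\alpha\wedge\bar\alpha\wedge\Theta=0$, so it vanishes on $\F$. Hence the map $X'_y\to B$ is constant on a local lift of $\Lambda$, and therefore on the Zariski closure of that lift. On the other hand, the eigenforms vanish on $\F$, so $\lambda_j\wedge\beta^r=0$. Thus they belong to $H$, and are pulled back from $B$. It follows that the pull-back of $y$ to $Z$ is nilpotent.

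By continuity, all of $Y$ is mapped into the nilpotent cone of $M(Z)$, which is compact. A morphism from the irreducible variety $Y_B$ to the affine variety $M_B(Z)$ with bounded image is constant.

$(2)$ \emph{These pull-backs have finite monodromy.} Let $R$ be the direct sum of the distinct pull-backs. Its traces are invariant under $\operatorname{Aut}(\CC)$, so they lie in $\Z$ by Proposition \ref{prop:integral}. Let $\Gamma$ be the monodromy group of $R$, and let $\gamma_1,\dots,\gamma_d\in\Gamma$ be a basis of the algebra that it spans. This algebra is semisimple, so the linear map $a\mapsto(\tr a\gamma_j)_j$ is injective on it. This map sends $\Gamma$ into $\Z^d$. Hence $\Gamma$ is discrete.

Every $Y$ contains a variation. So by $(1)$, $R$ is the pull-back of a variation on $X$ whose Higgs field vanishes on $\F$. Let $\mathcal D$ be its period domain. Since $\Gamma$ is discrete, the period map is a holomorphic map from $Z$ to the complex space $\Gamma\backslash\mathcal D$. One of its fibres contains an open piece of $\Lambda$, which is Zariski dense in $Z$. So the period map is constant. Then $\Gamma$ fixes a point of $\mathcal D$, whose stabiliser is compact, and $\Gamma$ is finite.

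Each $\rho_i$ pulls back to a summand of $R$, so the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Bigness passes to finite \'etale covers. The direct image of a variation under such a cover is a variation, and it has a generically immersive period map if the original one does. So we may assume that the image of $\rho$ is torsion-free, with connected Zariski closure.

By \cite[Th\'eor\`eme 1]{CCE}, the Shafarevich variety of $\rho$ is then projective. As $\rho$ is big, $X$ is bimeromorphic to it. Being K\"ahler, $X$ is projective by Moishezon's theorem. The nontrivial irreducible summands of $\rho$ are representations of a connected semisimple group in which the image of $\rho$ is Zariski dense. So they are strongly irreducible with trivial determinant, and Theorem \ref{thm:precise} applies.
\end{proof}

\section{Euler characteristic and simplicial volume}

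We use two facts about an aspherical compact K\"ahler manifold $X$. First, if $\chi(X)\neq0$, then $\pi_1(X)$ and its finite index subgroups have no nontrivial solvable normal subgroup \cite{CG}. Second, a faithful representation of $\pi_1(X)$ is big. Indeed $\pi_1(X)$ is torsion-free, so the resolution of a subvariety with finite monodromy would lift to the contractible universal cover. The subvariety would then be null-homologous, which is impossible in a K\"ahler manifold.

\begin{proof}[Proof of Theorem \ref{thm:invariants}]
Let $G$ be the Zariski closure of $\Gamma=\pi_1(X)$ in $\GL_N(\CC)$. Let $\rho$ be the projection of $\Gamma$ to the quotient of $G$ by its solvable radical. Its kernel is solvable. By Theorem \ref{thm:main}, it suffices to prove that $\rho$ is big. If $X$ is aspherical and $\chi(X)\neq0$, this follows from the two facts above.

Suppose that $\|X\|>0$ and that $\rho$ is not big. After passing to a finite cover, $\rho(\Gamma)$ is torsion-free. Then $\rho$ factors through a meromorphic map from $X$ to a compact complex manifold of smaller dimension \cite[Section 2.2]{CCE}. So the fundamental class of $X$ has zero image in the real homology of $\rho(\Gamma)$. The kernel of $\rho$ is amenable, so by Gromov's mapping theorem \cite{Gr82} the seminorm of this image equals $\|X\|$. This is a contradiction.
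\end{proof}

Recall that real characteristic classes of flat bundles with real algebraic structure group are bounded \cite{Gr82,Bu}. The next lemma reduces low rank variations to this fact. For a finer study of variations of type $(1,1,1)$, see \cite{LS}.

\begin{lemma}\label{lem:bounded}
On a smooth projective variety, the class of the energy form $\beta$ of a variation of rank at most three is bounded.
\end{lemma}
\begin{proof}
We may assume that the variation is irreducible and not unitary. If it has two nonzero Hodge bundles, then by \eqref{eq:hodge} the class $[\beta]/2\pi$ is the first Chern class of a maximal definite subbundle of a flat $U(p,q)$-bundle. So it is bounded.

Otherwise $E=E^2\oplus E^1\oplus E^0$ is a sum of line bundles, with $\theta_1,\theta_2\neq0$ and $\theta_1\wedge\theta_2=0$. All products $\beta_p\wedge\beta_q$ then vanish. By the Hodge index theorem, $[\beta_1]$ and $[\beta_2]$ are positive multiples of $[\beta]$. By \eqref{eq:hodge}, the two classes $c_1(E^p)-c_1(E^{p-1})$, for $p=1,2$, are multiples of $[\beta]$ with sum $[\beta]/2\pi$. Choose $p$ for which the multiple is positive.

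The Higgs bundle $(E^p\oplus E^{p-1},\theta_p)$ is then stable. Its discriminant vanishes because $[\beta]^2=0$. By \cite{Si88} it defines a flat $PU(1,1)$-bundle, whose Euler class is $\pm(c_1(E^p)-c_1(E^{p-1}))$. This class is bounded, hence so is $[\beta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gromov}]
We may pass to finite covers. Semisimplify the given representation, and take a cover on which its Zariski closure is connected and its image has torsion-free determinant in each irreducible summand. The summands are then strongly irreducible, and we can twist each by a character so that its determinant becomes trivial. Let $\rho$ be the sum of the twisted summands of rank two or three.

The kernel of $\rho$ is solvable, hence trivial since $\chi(X)\neq0$. So $\rho$ is big. Its Zariski closure is semisimple, so $X$ is projective, as in the proof of Theorem \ref{thm:main}. By Theorem \ref{thm:precise}, there is a sum of variations of rank at most three whose energy form $\beta$ is positive at a general point. Thus $\int_X\beta^n>0$, where $n=\dim_\CC X$. By Lemma \ref{lem:bounded} the class $[\beta]^n$ is bounded, and therefore $\|X\|>0$.
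\end{proof}

\end{document}
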